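\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{df}{Definition}

\newcommand{\RM}{\mathbb{R}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\QM}{\mathbb{Q}}
\newcommand{\TM}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{On the Long Time Stability of Periodic Solutions of the Generalized BBM and KdV Equations to Subharmonic Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
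\maketitle

\begin{abstract}
We study periodic traveling waves of arbitrary amplitude of the generalized Benjamin-Bona-Mahony and Korteweg-de Vries equations, under perturbations whose period is $N$ times that of the wave. For $N\geq2$ every such wave is a saddle point of the constrained energy, and nonlinear stability has been known only in integrable cases. We prove that, for almost every wave and every $N$, spectral stability implies nonlinear stability beyond all orders: a perturbation of size $\eps$ in the energy space remains of size $\cO(\eps)$, up to translation, for a time longer than any power of $1/\eps$. For the generalized KdV equation the nonlinearity may be any polynomial of degree at least two. The proof combines a normal form along the circle of translates of the wave with the invariance of action integrals. The necessary nonresonance conditions are verified by analytic continuation to the harmonic and solitary wave limits.
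\end{abstract}

\section{Introduction}

This paper concerns the spatially periodic traveling waves of the generalized Benjamin-Bona-Mahony (gBBM) equation
\begin{equation}
u_t-u_{xxt}+u_x+f(u)_x=0\label{gbbm}
\end{equation}
and of the generalized Korteweg-de Vries (gKdV) equation
\begin{equation}
u_t+u_{xxx}+f(u)_x=0.\label{gkdv}
\end{equation}
The function $f$ is real analytic on $\RM$ in \eqref{gbbm}, and is a real polynomial of degree at least two in \eqref{gkdv}. For $f(u)=u^2$ these are the two classical models of long water waves. Apart from \eqref{gkdv} with $\deg f\leq3$ they are not known to be integrable, and one has only the conservation of mass, momentum and energy to work with.

For the usual solitary waves these quantities suffice. Outside of a degenerate case, such a wave is either exponentially unstable or a constrained minimizer of the energy, and a minimizer is orbitally stable \cite{GSS,PW}. The same method applies to a $T$-periodic wave when the perturbation also has period $T$. For \eqref{gbbm} this was done by Johnson \cite{J}, who derived instability indices from the periodic Evans function, gave sufficient conditions for orbital stability, and raised the question of whether a spectrally stable periodic wave might be nonlinearly unstable. See \cite{J2,BJK,BMR} for \eqref{gkdv} and related equations.

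The question changes in character for subharmonic perturbations, that is, those of period $NT$ with $N\geq2$. The derivative of the wave then has $2N$ zeros, so the Hessian of the energy has at least $2N-1$ negative directions. Fixing the mass and momentum removes at most two. Every periodic wave is therefore a saddle, and conservation of energy does not prevent modes of negative and positive energy from growing together.

Earlier work on such perturbations is of three kinds. There are spectral results: modulational instability indices \cite{BrJ,J}, and spectral stability of small waves \cite{H,HK,HP} and of KdV cnoidal waves \cite{BD}. There is the theorem of Jin, Liao and Lin \cite{JLL} that spectral instability implies nonlinear instability. Finally, for integrable equations a higher conservation law restores positivity and yields orbital stability, as was shown for KdV \cite{DK,ND}, the defocusing Schr\"odinger equation \cite{GP} and the Benjamin-Ono equation \cite{CGP}. Bukieda and de Rijk \cite{BdR} have recently extended this to localized perturbations for KdV, and they point to gKdV as a case where no such functional is available. We know of no published nonlinear stability result with $N\geq2$ for a non-integrable equation of the form \eqref{gbbm} or \eqref{gkdv}.

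Our main result, Theorem \ref{main}, is that for almost every wave $\phi$ and every $N$ the spectrum decides the matter on all polynomial time scales. Write
\[
d(u)=\inf_{x_0\in\RM}\|u-\phi(\cdot-x_0)\|_{H^1_{\rm per}([0,NT])}.
\]
If $\phi$ is spectrally stable to $NT$-periodic perturbations, then for every $n$ and all data with $\eps=d(u(0))$ small enough,
\begin{equation}
d(u(t))\leq C\eps\qquad\text{for }|t|\leq\eps^{-n}.\label{estimate}
\end{equation}
Otherwise, some perturbations of size $\eps$ reach a fixed size in time $\cO(|\log\eps|)$. The amplitude of $\phi$ is arbitrary, the equation need not be close to an integrable one, and the perturbation need only have finite energy. The theorem covers almost every periodic wave of \eqref{gkdv}, and almost every periodic wave of \eqref{gbbm} with $f(u)=u^{p+1}$. For general $f$ in \eqref{gbbm} we assume that the wave can be deformed to zero amplitude. We do not claim stability for all time when $N\geq2$.

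Time scales such as \eqref{estimate} are familiar from Birkhoff normal form theory. That theory mostly treats very smooth solutions near a constant state or a plane wave \cite{BG,FGL}; for small solutions of gKdV see \cite{BeG2}. Near large KdV waves there are results on fixed polynomial time scales for small perturbations of the integrable equation \cite{KM,Hu}. Closest to our work is that of Bernier and Gr\'ebert \cite{BeG}, who showed that the low actions of small solutions of semilinear equations are almost conserved in the energy space. There a coercive energy controls the solution. Here we use almost conserved actions to repair an energy that is not coercive.

Three difficulties arise. First, the flow of \eqref{gkdv} is not smooth on $H^1$, and neither is the passage to a frame that follows the wave. We work instead with the gauge transformed flow of \cite{St,CKSTT}, which is smooth, and we keep the translation angle as a variable. The translates of $\phi$ then form an invariant circle of a smooth map whose linear part is a compact perturbation of the identity. Second, this map is not symplectic. It does preserve the action of loops of constant mass and momentum, which allows us to build adiabatic invariants from a non-symplectic normal form by an idea of Kruskal \cite{K}. Third, there are no external parameters, and the frequencies of gKdV are completely resonant at zero amplitude. We prove their independence by continuing them to KdV cnoidal waves and passing to the solitary wave limit.

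The paper is arranged as follows. Section 2 parametrizes the waves and records what we need about the Cauchy problem. Section 3 describes the spectrum of the linearization. Section 4 proves \eqref{estimate} under a Diophantine condition, along with the complementary instability statement. Section 5 shows that this condition holds almost everywhere, and Section 6 contains some closing remarks.

\section{Properties of the Periodic Traveling Waves}

Put $g(u)=u+f(u)$ for gBBM and $g=f$ for gKdV, and let $G'=g$. In displays with two cases, the first refers to gBBM and the second to gKdV. A wave $u=\phi(x-ct)$, with $c\neq0$ for gBBM, satisfies
\[
c\phi''-c\phi+g(\phi)=a\qquad\text{or}\qquad\phi''-c\phi+g(\phi)=a
\]
for some constant $a$. We consider nonconstant periodic solutions with minimal period $T$, translated so that the maximum is at $x=0$. Then $\phi$ is even. Let $b\pm r$, $r>0$, be its extreme values, and let
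\[
\gamma(b,r,s)=2G[b-r,\,b+rs,\,b+r]
\]
be twice the second divided difference of $G$. This function is analytic, and for $|s|\leq1$ it is an average of $g'$ over $[b-r,b+r]$. Integrating the profile equation and factoring out the turning points gives $\phi=b+r\cos\psi$, where $\psi(0)=0$, $\psi'>0$ and
\begin{equation}
(\psi')^2=\frac{\gamma(b,r,\cos\psi)}{c}-1\qquad\text{or}\qquad(\psi')^2=\gamma(b,r,\cos\psi)-c.\label{angle}
\end{equation}
Thus the waves correspond exactly to the triples $(b,r,c)$, $r>0$, for which the right side is positive for all $\psi$. The phrase ``almost every wave'' refers to Lebesgue measure on this open set. It has the same meaning in the coordinates $(a,E,c)$ of \cite{J}.

Fix $N\geq1$, put $\kappa=2\pi/(NT)$ and $z=\kappa x\in\TM=\RM/2\pi\ZM$, and multiply time by $\kappa c$ for gBBM and by $\kappa^3$ for gKdV. Write $\langle u\rangle$ for the mean over $\TM$, $\langle u,v\rangle=\langle uv\rangle$, and $\|\cdot\|$ for the norm of $H^1=H^1(\TM)$. Let $e_j=e^{ijz}$ and $\tau_\theta u=u(\cdot-\theta)$. Both equations become $u_t=J\nabla H(u)$ with $J=\partial_z\cD^{-1}$, where
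\[
\cD=1-\kappa^2\partial_z^2,\quad H=-\frac1c\langle G(u)\rangle\qquad\text{or}\qquad\cD=1,\quad H=\Big\langle\frac{u_z^2}{2}-\frac{G(u)}{\kappa^2}\Big\rangle.
\]
The mass is $M=\langle u\rangle$ and the momentum is $P=\frac12\langle\cD u,u\rangle$. The wave is a critical point of $\cE=H+c_1P+c_2M$, with $c_1=1$ or $c/\kappa^2$ and a suitable $c_2$. The Hessian of $\cE$ at $\phi$ is
\[
\cL=\cD-q,\quad q=\frac{g'(\phi)}{c}\qquad\text{or}\qquad\cL=-\partial_z^2-q,\quad q=\frac{g'(\phi)-c}{\kappa^2}.
\]
The linearization in the frame of the wave is $\cA=J\cL$, and $\cL\phi'=0$. We also set
\[
m=1\qquad\text{or}\qquad m=-\langle q\rangle.
\]

We now extend the family of operators $\cA$ through $r=0$, to an open parameter set $\Lambda\subset\RM^3$.

For gBBM, consider all $(b,r,c)\in\RM^3$ with $c\neq0$ and $\gamma(b,r,s)/c>1$ for $|s|\leq1$. Let $\Lambda$ be the union of the components of this set that meet $\{r=0\}$, and call the waves in $\Lambda$ \emph{admissible}. At $r=0$ we have $q=g'(b)/c=1+N^2\kappa^2$.

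\begin{lem}\label{admissible}
If $g'$ is monotone or has no zeros, then all periodic waves of gBBM are admissible. This applies to every positive multiple of $f(u)=u^{p+1}$, $p=1,2,\dots$.
\end{lem}

\begin{proof}
If $g'$ has no zeros, decrease $|c|$ until it is less than $\min|g'|$ on $[b-r,b+r]$, and then decrease $r$ to zero. If $g'/c$ is nondecreasing, then $\gamma/c$ is nondecreasing in each node of the divided difference, so we may move the lower turning point up to the upper one. The nonincreasing case is symmetric.
\end{proof}

For gKdV, write $\gamma=f'(b)+r\gamma_1(b,r,s)$ and $c=f'(b)-r\sigma$. Here $\gamma_1$ is analytic and $\gamma_1(b,0,s)=f''(b)s/3$. In the variable $z$,
\begin{equation}
\psi_z^2=\varpi^2(\sigma+\gamma_1),\qquad q=\varpi^2\Big(\sigma+\frac{f'(b+r\cos\psi)-f'(b)}{r}\Big),\label{kdvfamily}
\end{equation}
where $\varpi=\sqrt r/\kappa$ equals $\frac{N}{2\pi}\int_0^{2\pi}(\sigma+\gamma_1)^{-1/2}d\psi$. With this last formula for $\varpi$, \eqref{kdvfamily} makes sense on
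\[
\Lambda=\big\{(b,r,\sigma)\in\RM^3:\ \sigma+\gamma_1(b,r,s)>0\text{ for }|s|\leq1\big\}.
\]
This set lies above the graph of a continuous function on $\RM^2$, so it is connected. Its part with $r>0$ consists of all the periodic waves of gKdV.

In both cases $q$ is smooth, even and $2\pi/N$-periodic. As a function of $p\in\Lambda$ with values in $C^1(\TM)$, it extends holomorphically to a complex neighborhood of any compact set. The same is true of $\kappa$ for gBBM.

We close this section with the Cauchy problem. The gBBM equation is an analytic ordinary differential equation in $H^1$, and conservation of $P$ makes its flow global. In place of gKdV we use the gauge transformed equation
\begin{equation}
u_t=J\nabla H(u)+\kappa^{-2}\langle f'(u)\rangle u_z.\label{gauged}
\end{equation}
Its solutions differ from those of gKdV by a time dependent translation, which does not affect $d(u)$. We quote the following result of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}; see also \cite{St}.

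\begin{quote}
\emph{Let $f$ be a polynomial. For each ball in $H^1(\TM)$ there is $t_0>0$ such that \eqref{gauged} with data in the ball has a solution in $C([-t_0,t_0];H^1)$. It is obtained by contraction in a Bourgain space, in which it is unique, and it depends analytically on the data.}
\end{quote}
These solutions conserve $M$, $P$ and $H$, as one sees by approximation with smooth solutions.

Let $S$ be the time $2\pi$ map of gBBM or of \eqref{gauged}. It is defined and smooth on a neighborhood of the circle $\{\tau_\theta\phi\}$, it commutes with translations, and $d(u(t))\leq Cd(u(0))$ there for $|t|\leq2\pi$. In both cases the wave travels with speed $m$, so
\[
S\phi=\tau_\alpha\phi,\qquad\alpha=2\pi m.
\]
In the frame of the wave, the linearization of \eqref{gauged} is $v_t=\cA v+\kappa^{-2}\langle f''(\phi)v\rangle\phi'$. Since $\cA\phi'=0$ and $\langle f''(\phi)\phi'\rangle=0$, it follows that
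\begin{equation}
S'(\phi)v=\tau_\alpha\big(e^{2\pi\cA}v+\beta(v)\phi'\big),\label{linearS}
\end{equation}
where $\beta$ is a bounded linear functional with $\beta(\phi')=0$. For gBBM this holds with $\beta=0$.

\section{The Spectrum of the Linearized Operator}

The operator $\cA$ on $L^2(\TM)$ has compact resolvent. We call the wave \emph{spectrally stable} (to $NT$-periodic perturbations) if all eigenvalues of $\cA$ are purely imaginary. In the notation of \cite{J}, this means that the Evans function $D(\mu,\lambda)$ has no zeros with ${\rm Re}\,\mu\neq0$ and $\lambda^N=1$.

Let $\iota=1$ for gBBM and $\iota=3$ for gKdV. Given $j_0>N$, define the disjoint discs
\[
D_0=\{|\lambda|<(j_0-\tfrac12)^\iota\},\qquad D_j=\{|\lambda-ij^\iota|<\tfrac14|j|^{\iota-1}\},\quad|j|\geq j_0.
\]
To an eigenvalue $i\nu_j$ with label $j$ we associate the number
\begin{equation}
\delta_j=\nu_j-j\qquad\text{or}\qquad\delta_j=\nu_j-j^3-mj.\label{delta}
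\end{equation}
In both cases $\nu_j\equiv mj+\delta_j$ modulo $\ZM$.

\begin{prop}\label{spectrum}
Given a compact subset of $\Lambda$, the following hold on it for all large $j_0$.
\begin{enumerate}
\item[(i)] The spectrum of $\cA$ consists of $2j_0-1$ eigenvalues in $D_0$, counted with multiplicity, and one simple eigenvalue $i\nu_j$ in each $D_j$, $|j|\geq j_0$. Moreover $|\delta_j|\leq C/|j|$. This is true uniformly on a complex neighborhood of the compact set.
\item[(ii)] The spectrum is symmetric about both axes, and $\nu_j$ is real for $|j|\geq j_0$. Zero has algebraic multiplicity at least three.
\item[(iii)] There are eigenfunctions $v_j=e_j(1+w_j)$, $|j|\geq j_0$, with $\|w_j\|_{H^k}\leq C_k/|j|$ for every $k$. Let $v_j$, $|j|<j_0$, be any basis of the spectral subspace of $D_0$. Then $We_j=v_j$ defines an automorphism of $H^1$, and $W(\theta)=\tau_\theta W\tau_{-\theta}$ is a $C^\infty$ function of $\theta$ in operator norm.
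\end{enumerate}
\end{prop}

\begin{proof}
With $q_0=q-\langle q\rangle$ we have $\widehat{\cA v}(l)=iA_l\hat v(l)-iB_l\widehat{q_0v}(l)$, where
\[
B_l=\frac{l}{1+\kappa^2l^2},\quad A_l=l-\langle q\rangle B_l\qquad\text{or}\qquad B_l=l,\quad A_l=l^3+ml.
\]
For $\lambda$ outside all of the discs, $\sup_l|B_l|/|\lambda-iA_l|\leq C/j_0$. By a Neumann series, such $\lambda$ lie in the resolvent set, and they remain so when $q_0$ is replaced by $tq_0$, $0\leq t\leq1$. Continuity of the Riesz projections in $t$ gives the count in (i).

Let $i\nu\in D_j$ be an eigenvalue with eigenfunction $v$. For $n\neq0$,
\[
\hat v(j+n)=\epsilon_n\widehat{q_0v}(j+n),\qquad\epsilon_n=\frac{B_{j+n}}{A_{j+n}-\nu}.
\]
For gBBM, $|\epsilon_n|\leq C/(|n|(1+|j+n|))$, and for gKdV, $|\epsilon_n|\leq C/|nj|$. In both cases $|\epsilon_n|\leq C/|j|$. Hence $\hat v(j)\neq0$, and we can write $v=e_j(1+w)$ with $\langle w\rangle=0$ and
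\[
\|w\|_{H^k}\leq\frac{C}{|j|}\|q_0(1+w)\|_{H^k}.
\]
Since $w$ is smooth, this gives the bounds on $w_j$. The $j$-th Fourier coefficient of the equation reads $\nu-A_j=-B_j\langle q_0w\rangle$, which proves the bound on $\delta_j$ for gBBM. For gKdV it first gives $\nu=A_j+\cO(1)$. It follows that $\epsilon_n=(3jn)^{-1}+\cO(j^{-2})$ uniformly in $n$: expand for $|n|\leq|j|/2$, and use the previous bound otherwise. Therefore
\[
\delta_j=-\sum_{n\neq0}\frac{\hat q_0(-n)\hat q_0(n)}{3n}+\cO(1/|j|)=\cO(1/|j|),
\]
the summand being odd in $n$. Nothing in the proof of (i) requires the parameters to be real.

The $H^1$ norm of $(W-I)e_j=e_jw_j$ is $\cO(\|e_j\|/|j|)$, so $W-I$ is Hilbert-Schmidt. Applying the Riesz projections shows that $W$ is injective, and so it is invertible. Since $W(\theta)e_j=e_j(1+\tau_\theta w_j)$, the same bounds control all $\theta$-derivatives of $W(\theta)$ in Hilbert-Schmidt norm. This proves (iii).

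The operator $\cA$ is real and anticommutes with $z\mapsto-z$. This gives the symmetries, which force the single eigenvalue in $D_j$ to be imaginary. Suppose $r>0$. The independent functionals $M'(\phi)$ and $P'(\phi)$ vanish on the range of $\cA$, and hence on the spectral subspaces of all nonzero eigenvalues. By (iii) they remain independent on the generalized kernel $\cN$. Both vanish on $\phi'\in\cN$, so $\dim\cN\geq3$. The characteristic polynomial of $\cA$ on the spectral subspace of $D_0$ is analytic in $p$, so its divisibility by $\lambda^3$ extends to $r\leq0$.
\end{proof}

Let $\cZ=\{j\geq1:j\neq N\}$. By Proposition \ref{spectrum} we can list the spectrum as a triple zero together with $\pm i\nu_j$, $j\in\cZ$. The labels below $j_0$ are assigned arbitrarily. We put $\nu_{-j}=-\nu_j$ and use \eqref{delta} for all labels.

\begin{df}
A point of $\Lambda$ is \emph{nonresonant} if the numbers $1$ and $\nu_j$, $j\in\cZ$, together with $m$ in the case of gKdV, are linearly independent over $\QM$. A spectrally stable nonresonant wave is \emph{Diophantine} if for all $n$ and $j_*$ there are $\eta,\varsigma>0$ such that
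\begin{equation}
\dist\Big(km+\sum_{j\in\cZ}\ell_j\delta_j,\ \ZM\Big)\geq\eta(1+|k|)^{-\varsigma}\label{dioph}
\end{equation}
for all $k\in\ZM$ and all integer sequences $\ell$ with $\sum|\ell_j|\leq n$ and $\ell_j\neq0$ for some $j\leq j_*$.
\end{df}

Relabeling finitely many eigenvalues shifts $k$ by a bounded amount, so the definition does not depend on the labels. At a nonresonant point zero has multiplicity exactly three and all other eigenvalues are simple.

For functions of mean zero let $\Omega(v,w)=\langle J^{-1}v,w\rangle$.

\begin{lem}\label{signature}
Suppose $\phi$ is spectrally stable and nonresonant, and choose eigenfunctions as in Proposition \ref{spectrum} with $v_{-j}=\bar v_j$.
\begin{enumerate}
\item[(i)] $M'(\phi)$ and $P'(\phi)$ vanish on each $v_j$, $|j|\in\cZ$. There is a real basis $\phi',n_1,n_2$ of $\cN$ such that $n_1,n_2$ are dual to $M'(\phi),P'(\phi)$, and $\cA n_i\in\RM\phi'$.
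\item[(ii)] The form $\langle\cL v,\bar w\rangle$ makes these $v_j$ orthogonal to each other and to $\cN$. The numbers
\[
E_j=\langle\cL v_j,\bar v_j\rangle=i\nu_j\Omega(v_j,\bar v_j)
\]
are nonzero, and $E_j/j^2$ has a positive limit. In particular the set $\cZ_-=\{j\in\cZ:E_j<0\}$ is finite.
\end{enumerate}
\end{lem}

\begin{proof}
By the proof of Proposition \ref{spectrum}(ii), the common kernel of the two functionals contains the range of $\cA$ and meets $\cN$ in $\RM\phi'$. This gives (i). Orthogonality holds because $\cA$ is skew for the form in (ii). If $E_j=0$, then $\cL v_j$ annihilates a basis, so $\cL v_j=0$, contradicting $\nu_j\neq0$. The limit follows from $\|w_j\|\to0$.
\end{proof}

\section{Subharmonic Perturbations: Nonlinear Stability and Instability Results}

\subsection{A Normal Form Along the Circle of Translates}

Let $\phi$ be Diophantine. Let $Y$ be the space of real $\xi=\sum\xi_je_j\in H^1$ with $\xi_0=\xi_{\pm N}=0$. The map
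\[
(\theta,\tilde\mu,\xi)\mapsto\tau_\theta(\phi+\tilde\mu_1n_1+\tilde\mu_2n_2)+W(\theta)\xi
\]
from $\TM\times\RM^2\times Y$ to $H^1$ is smooth. By Proposition \ref{spectrum}(iii) it is a local diffeomorphism at each point $(\theta,0,0)$. By Lemma \ref{signature}(i), the value $\mu$ of $(M-M(\phi),P-P(\phi))$ at the image point equals $\tilde\mu$ up to terms of second order. We use $\mu$ as a coordinate in place of $\tilde\mu$. Writing $\zeta=(\theta,\mu,\xi)$ and $|\zeta|=|\mu|+\|\xi\|$, we obtain a smooth map
\begin{equation}
\Gamma(\zeta)=\tau_\theta(\phi+\mu_1n_1+\mu_2n_2)+W(\theta)\xi+\cO(|\zeta|^2).\label{chart}
\end{equation}
All estimates are uniform in $\theta$ by compactness. Note that $\xi$ is not translated in \eqref{chart}. This is the reason that $\Gamma$ is smooth.

Using the local inverse of $\Gamma$ at $(\theta+\alpha,0,0)$, we lift $S$ to a smooth map $F$ with $\Gamma\circ F=S\circ\Gamma$. Since $W(\theta)e_j=e^{ij\theta}\tau_\theta v_j$, formula \eqref{linearS} and translation invariance give, modulo multiples of $\tau_{\theta+\alpha}\phi'$,
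\[
S'(\tau_\theta\phi)W(\theta)e_j\equiv e^{2\pi i(\nu_j-mj)}W(\theta+\alpha)e_j,\qquad S'(\tau_\theta\phi)\tau_\theta n_i\equiv\tau_{\theta+\alpha}n_i.
\]
Therefore
\begin{equation}
F(\zeta)=\big(\theta+\alpha+h(\zeta),\ \mu,\ D\xi+X(\zeta)\big),\qquad De_j=e^{2\pi i\delta_j}e_j,\label{map}
\end{equation}
with $h=\cO(|\zeta|)$ and $X=\cO(|\zeta|^2)$. The operator $D$ is an isometry of $Y$ and does not depend on $\theta$.

For $\vartheta\in\TM^{\cZ_-}$ let $\rho_\vartheta$ multiply $\xi_{\pm j}$ by $e^{\pm i\vartheta_j}$ for $j\in\cZ_-$, and fix $\theta$, $\mu$ and all other $\xi_j$.

\begin{lem}\label{normalform}
For every $n$ there is a smooth change of variables
\[
\Theta(\zeta)=\big(\theta+\cO(|\zeta|),\ \mu,\ \xi+\cO(|\zeta|^2)\big)
\]
near $|\zeta|=0$ such that $\tilde F=\Theta^{-1}\circ F\circ\Theta$ satisfies
\[
\tilde F(\rho_\vartheta\zeta)-\rho_\vartheta\tilde F(\zeta)=\cO(|\zeta|^n).
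\]
The same bound holds for the first derivatives in $\vartheta$.
\end{lem}

\begin{proof}
Expand in $(\mu,\xi)$, and say that terms of degree $s$ in $h$ and of degree $s+1$ in $X$ have weight $s$. They are continuous homogeneous polynomials that depend smoothly on $\theta$. By Taylor's theorem it suffices to make the terms of weights $1,\dots,n$ equivariant under $\rho_\vartheta$.

Let $(h_s,X_s)$ be the terms of weight $s$, and let $F_0(\zeta)=(\theta+\alpha,\mu,D\xi)$. Conjugation by $(\theta+\chi,\mu,\xi+Z)$, with $(\chi,Z)$ of weight $s$, leaves the lower weights unchanged. It replaces $(h_s,X_s)$ by
\[
\big(h_s+\chi-\chi\circ F_0,\ \ X_s+DZ-Z\circ F_0\big).
\]
Let $[h_s]$ and $[X_s]$ be the averages over $\vartheta$ of $h_s\circ\rho_\vartheta$ and $\rho_{-\vartheta}X_s\circ\rho_\vartheta$. Set $\cU\chi=\chi\circ F_0$ and $\cU Z=D^{-1}Z\circ F_0$. We must solve
\begin{equation}
(\cU-1)\chi=h_s-[h_s],\qquad(\cU-1)Z=D^{-1}(X_s-[X_s]).\label{homological}
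\end{equation}

Expand either right side as $\sum_ke^{ik\theta}Q_k(\mu,\xi)$. In the supremum norm on the unit ball, $Q_k$ decays faster than any power of $k$, and $\cU$ acts isometrically on each term. If $\xi$ is a trigonometric polynomial, then $Q_k$, or each of its Fourier coefficients in the vector valued case, is a finite sum of monomials. The operator $\cU$ multiplies such a monomial by $e^{2\pi i\Delta}$, where
\[
\Delta=km+\sum\ell_j\delta_j,\qquad\sum|\ell_j|\leq s+2.
\]
Because the average has been removed, $\ell_j\neq0$ for some $j\in\cZ_-$. So \eqref{dioph} gives $\dist(\Delta,\ZM)\geq\eta_k:=\eta(1+|k|)^{-\varsigma}$.

Choose a smooth $1$-periodic function $\sum_lc_{k,l}e^{2\pi ilt}$ that equals $(e^{2\pi it}-1)^{-1}$ when $\dist(t,\ZM)\geq\eta_k$ and has $C^2$ norm $\cO(\eta_k^{-3})$. Then $\sum_l|c_{k,l}|\leq C\eta_k^{-3}$. Hence the series
\[
\sum_k\sum_lc_{k,l}\,\cU^l\big(e^{ik\theta}Q_k\big)
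\]
converges, with all its $\theta$-derivatives, to a continuous homogeneous polynomial. It solves \eqref{homological} when $\xi$ is a trigonometric polynomial, and therefore for all $\xi$. Its real part is a real solution. Induction on $s$ completes the proof.
\end{proof}

\subsection{Long Time Stability}

The \emph{action} of a $C^1$ loop $u(\vartheta)$ in $H^1$ with constant mean is
\[
\cI(u)=\frac12\int_0^{2\pi}\Omega\big(u(\vartheta)-u(0),u_\vartheta(\vartheta)\big)\,d\vartheta.
\]
This is a continuous quadratic functional of the loop.

\begin{lem}\label{action}
If $M$ and $P$ are constant on a $C^1$ loop $u$ in the domain of $S$, then $\cI(S\circ u)=\cI(u)$.
\end{lem}

\begin{proof}
Let $u(t,\vartheta)$ be the solution with data $u(\vartheta)$. For gKdV, $u$ and $u_\vartheta$ are continuous with values in $H^1$ and are $C^1$ in $t$ with values in $H^{-2}$, while $\Omega$ is continuous on $H^1\times H^{-2}$. For gBBM they are $C^1$ in $t$ with values in $H^1$. We may therefore differentiate in $t$ and integrate by parts in $\vartheta$:
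\[
\frac{d}{dt}\cI(u(t,\cdot))=\int_0^{2\pi}\Omega(u_t,u_\vartheta)\,d\vartheta=\int_0^{2\pi}\big(\partial_\vartheta H(u)+\omega\,\partial_\vartheta P(u)\big)\,d\vartheta.
\]
Here $\omega=0$ for gBBM and $\omega=\kappa^{-2}\langle f'(u)\rangle$ for \eqref{gauged}. The first term integrates to zero, and the second vanishes because $P$ is constant.
\end{proof}

\begin{thm}\label{stable}
Let $\phi$ be spectrally stable to $NT$-periodic perturbations and Diophantine. There is $C>0$, and for every $n$ there is $\eps_n>0$, such that whenever $0<\eps=d(u(0))\leq\eps_n$, the solution exists and satisfies $d(u(t))\leq C\eps$ for $|t|\leq\eps^{-n}$.
\end{thm}

\begin{proof}
Apply Lemma \ref{normalform} with $n+3$ in place of $n$, and put $\tilde\Gamma=\Gamma\circ\Theta$, so that $S\circ\tilde\Gamma=\tilde\Gamma\circ\tilde F$. For $j\in\cZ_-$ let $\rho^j_\vartheta$, $\vartheta\in\TM$, be the rotation of the pair $\xi_{\pm j}$ alone, and define
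\[
I_j(\zeta)=\cI\big(\vartheta\mapsto\tilde\Gamma(\rho^j_\vartheta\zeta)\big).
\]
The coordinate $\mu$ is constant on this loop, so Lemma \ref{action} applies. Together with Lemma \ref{normalform} it gives
\begin{equation}
I_j(\zeta)=\cI\big(\vartheta\mapsto\tilde\Gamma\tilde F\rho^j_\vartheta\zeta\big)=I_j(\tilde F\zeta)+\cO(|\zeta|^{n+3}).\label{almost}
\end{equation}

Next we find the leading term of $I_j$. By \eqref{chart}, up to a constant function of $\vartheta$ and an error $\cO(|\zeta|^2)$ in $C^1$, the loop is
\[
\tau_\theta\big(2\,{\rm Re}\,(\xi_je^{ij\theta}e^{i\vartheta}v_j)-\chi(\vartheta)\phi'\big),
\]
where $\chi=\cO(|\zeta|)$ comes from the first component of $\Theta$. Since $\Omega(\phi',v_j)=P'(\phi)v_j=0$ and $\Omega(\phi',\phi')=0$, the term $\chi\phi'$ does not contribute to the action. Thus
\[
I_j(\zeta)=-2\pi i\,\Omega(v_j,\bar v_j)|\xi_j|^2+\cO(|\zeta|^3)=-\frac{2\pi E_j}{\nu_j}|\xi_j|^2+\cO(|\zeta|^3).
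\]
On the other hand, $\cE$ is conserved and translation invariant, and $\cE'(\phi)=0$. By Lemma \ref{signature},
\[
\cE(\tilde\Gamma\zeta)-\cE(\phi)=Q(\mu)+\sum_{j\in\cZ}E_j|\xi_j|^2+\cO(|\zeta|^3)
\]
for a quadratic form $Q$ on $\RM^2$. Choose $C_0$ with $Q(\mu)+C_0|\mu|^2\geq|\mu|^2$, and set
\[
\cV(\zeta)=\cE(\tilde\Gamma\zeta)-\cE(\phi)+C_0|\mu|^2+\frac1\pi\sum_{j\in\cZ_-}\nu_jI_j(\zeta).
\]
The quadratic part of $\cV$ is $Q(\mu)+C_0|\mu|^2+\sum_{j\in\cZ}|E_j||\xi_j|^2$. It is comparable to $|\zeta|^2$ and independent of $n$. By \eqref{almost} we conclude that, for $|\zeta|$ small depending on $n$,
\[
C^{-1}|\zeta|^2\leq\cV(\zeta)\leq C|\zeta|^2,\qquad|\cV(\tilde F\zeta)-\cV(\zeta)|\leq C_n|\zeta|^{n+3}.
\]

Now $u(0)=\tilde\Gamma\zeta_0$ with $|\zeta_0|\leq C\eps$. As long as the iterates satisfy $|\tilde F^k\zeta_0|\leq C'\eps$, the change in $\cV$ over $\cO(\eps^{-n})$ steps is $\cO(\eps^3)$. For a suitable $C'$ independent of $n$, and $\eps$ small, this bound on the iterates therefore holds for all of those steps. It gives $d(S^ku(0))\leq C\eps$. Intermediate times are covered by the local estimate of Section 2, and the opposite direction of time by the symmetry $(z,t)\mapsto(-z,-t)$.
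\end{proof}

\begin{rem}
For $N=1$ the set $\cZ_-$ is empty. Indeed, the real plane spanned by ${\rm Re}\,v_j$ and ${\rm Im}\,v_j$ is invariant under the reflection $z\mapsto-z$, which anticommutes with $\cA$, so it contains a nonzero odd function. But $\cL\geq0$ on odd functions, since $\phi'$ has one sign on $(0,\pi)$. In this case $\cV$ is exactly conserved and the estimate holds for all time, as in the energy method.
\end{rem}

\subsection{Nonlinear Instability}

The converse statement is essentially known \cite{JLL}. We include the standard argument in the form that we need.

\begin{thm}\label{unstable}
If $\phi$ is not spectrally stable to $NT$-periodic perturbations, there are $\eps_0,C>0$ and, for all small $\eps$, solutions with $d(u(0))\leq\eps$ and $d(u(t))\geq\eps_0$ for some $|t|\leq C|\log\eps|$.
\end{thm}

\begin{proof}
The smooth map $\Psi=\tau_{-\alpha}S$ fixes $\phi$. Let $\lambda$ be an eigenvalue of $\cA$ of largest real part, with eigenfunction $v$, chosen real if $\lambda$ is real. Put $R=|e^{2\pi\lambda}|>1$ and $L=\Psi'(\phi)$. By \eqref{linearS} and Proposition \ref{spectrum}, $\|L^k\|\leq CR^{3k/2}$. Moreover $L^k{\rm Re}\,v$ has norm $\cO(R^k)$ and distance at least $R^k/C$ from $\RM\phi'$. By the discrete Duhamel formula and induction,
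\[
\Psi^k(\phi+\eps\,{\rm Re}\,v)=\phi+\eps L^k{\rm Re}\,v+\cO(\eps^2R^{2k})
\]
as long as $\eps R^k$ is less than a small constant. The distance from $\phi+w$ to the circle of translates is at least $\dist(w,\RM\phi')-C\|w\|^2$. It remains to choose $k$ so that $\eps R^k$ is comparable to a sufficiently small fixed constant.
\end{proof}

\section{Analysis of the Frequencies in the Harmonic and Solitary Wave Limits}

We now show that the Diophantine condition is generic, which gives our main theorem. The proof rests on one explicit computation, Lemma \ref{onepoint}, which we postpone to the end of the section.

\begin{thm}\label{main}
Consider the periodic waves of \eqref{gkdv} with $f$ a polynomial of degree at least two, or the admissible periodic waves of \eqref{gbbm} with $f$ real analytic. For almost every such wave $\phi$, and every $N\geq1$, one of the following holds.
\begin{enumerate}
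\item[(i)] The wave is spectrally stable to $NT$-periodic perturbations. There is $C>0$, and for every $n$ there is $\eps_n>0$, such that all data in $H^1_{\rm per}([0,NT])$ with $0<\eps=d(u(0))\leq\eps_n$ give solutions with $d(u(t))\leq C\eps$ for $|t|\leq\eps^{-n}$.
\item[(ii)] The wave is spectrally unstable to $NT$-periodic perturbations, and it is nonlinearly unstable on the time scale $|\log\eps|$, as in Theorem \ref{unstable}.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorems \ref{stable} and \ref{unstable}, it suffices to fix $N$ and show that almost every spectrally stable wave is Diophantine.

\emph{Step 1: almost every point of $\Lambda$ is nonresonant.} By Lemma \ref{onepoint}, each component of $\Lambda$ contains a nonresonant point $p_*$. Exhaust the component by countably many connected, relatively compact open sets $U$ containing $p_*$. On $U$, for all large $j_0$, the characteristic polynomial of $\cA$ on the spectral subspace of $D_0$ has the form
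\[
\lambda^3\prod_{j\in\cZ,\ j<j_0}(\lambda^2+\nu_j^2)
\]
and has analytic coefficients, by Proposition \ref{spectrum}. The individual $\nu_j$ may collide or become complex. Given integers $k_0,k_1,\ell_j$, not all zero and with $k_1=0$ for gBBM, form the product of
\[
k_0+k_1m+\sum_{j\in\cZ,\ j<j_0}\ell_j\nu_j
\]
over all permutations and sign changes of these $\nu_j$. The product is a polynomial in $m$ and the coefficients above, so it is analytic on $U$. It does not vanish at $p_*$, and hence its zero set has measure zero. Every resonant point lies in one of these countably many sets.

\emph{Step 2: a bound for large $k$.} This step is needed only for gKdV. By Lemma \ref{onepoint}, $m$ is not constant, so $\nabla m\neq0$ almost everywhere. Consider a spectrally stable nonresonant point with $\nabla m\neq0$. On a small cube around it the nonzero eigenvalues remain simple, and by symmetry they remain imaginary. By Proposition \ref{spectrum}(i) and Cauchy's estimate, the $\delta_j$ are real analytic there, with $|\delta_j|+|\nabla\delta_j|\leq C/j$. We may assume that some partial derivative $\partial m$ is bounded away from zero on the cube. Countably many such cubes cover the points under consideration.

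Fix $n$. For $\ell\neq0$ with $\sum|\ell_j|\leq n$, put $\Delta=km+\sum\ell_j\delta_j$ and let $j(\ell)$ be the largest index in the support of $\ell$. For $|k|\geq k(n)$, the derivative $|\partial\Delta|$ is comparable to $|k|$ on the cube. Hence the set where $\dist(\Delta,\ZM)<t$ has measure $\cO(t)$. There are at most $(2j+1)^n$ sequences $\ell$ with $j(\ell)=j$. By the Borel-Cantelli lemma and Step 1, almost every point of the cube has, for every $n$, a constant $\eta>0$ such that
\begin{equation}
\dist(\Delta,\ZM)\geq\eta\,k^{-2}j(\ell)^{-n-2}\qquad\text{for all such }\ell\text{ and }|k|\geq k(n).\label{weak}
\end{equation}

\emph{Step 3: removing the dependence on $j(\ell)$.} We follow an idea of \cite{BeG}. Fix a spectrally stable nonresonant wave, satisfying \eqref{weak} in the case of gKdV. For gBBM we may take $k=0$, since $m=1$. Fix $j_*$ and argue by induction on $n$. Suppose \eqref{dioph} holds for $n-1$ with constants $\eta,\varsigma$; for $n=1$ this hypothesis is empty. Let $|\delta_j|\leq C_1/j$. If
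\[
j(\ell)>\max\big\{j_*,\ 2C_1\eta^{-1}(1+|k|)^{\varsigma}\big\},
\]
reduce $|\ell_{j(\ell)}|$ by one. The new sequence is covered by the induction hypothesis, and $\Delta$ has changed by at most $\frac12\eta(1+|k|)^{-\varsigma}$. So \eqref{dioph} holds with $\eta/2$. Otherwise $j(\ell)$ is bounded by a polynomial in $|k|$. For large $|k|$, \eqref{weak} then gives a bound of the required form. This leaves finitely many pairs $(k,\ell)$, and for these $\Delta\notin\ZM$ by nonresonance.
\end{proof}

It remains to find the points $p_*$.

\begin{lem}\label{onepoint}
Every component of $\Lambda$ contains a nonresonant point with $r=0$ at which the spectrum of $\cA$ is purely imaginary. For gKdV the function $m$ is not constant on $\Lambda$.
\end{lem}

\begin{proof}
For gBBM, at $r=0$ the eigenfunctions are the $e_j$, and
\[
\nu_j=j-\frac{j(1+N^2\kappa^2)}{1+j^2\kappa^2}.
\]
For $j\in\cZ$ these rational functions of $\kappa^2$ have distinct poles, so they and the constant $1$ are linearly independent. It suffices to vary $c$ so that $\kappa^2$ is transcendental.

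For gKdV take $r=0$ and $f''(b)\neq0$. By \eqref{kdvfamily}, $q=\varpi^2(\sigma+f''(b)\cos\psi)$. Letting $r\to0$ in $\cL(\cos\psi)'=0$ gives $q'''+qq'=0$. Thus $q$ is a cnoidal wave. Up to translation,
\[
q=-12\wp(z+\omega_3),\qquad\omega_1=\pi/N,\quad\omega_3=iy\omega_1,
\]
for some $y>0$, where $\wp$ has half periods $\omega_1,\omega_3$. The amplitude of $q$ is positive, continuous in $\sigma$, and tends to zero as $\sigma\to\infty$. So uncountably many values of $y$ occur.

In Lemma \ref{lame} below we exhibit eigenvalues $\pm i\nu_j(y)$, $j\in\cZ$, that are imaginary and analytic in $y>0$. In Lemma \ref{independent} we show that the functions $1,m(y),\nu_j(y)$ are linearly independent over $\QM$. In particular $m$ is not constant, and the values of these functions are independent for all but countably many $y$. Choose such a $y$ among those that occur. Since $\nu_j=j^3+\cO(j)$, for large $j_0$ we have found $2j_0-4$ distinct nonzero eigenvalues in $D_0$. By Proposition \ref{spectrum} these and the triple zero exhaust the spectrum in $D_0$. Letting $j_0\to\infty$ shows that the point is nonresonant.
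\end{proof}

The next lemma is the squared eigenfunction description of the cnoidal spectrum \cite{BD}, in a form suited to the solitary wave limit $y\to0$. Put $\varrho=e^{-\pi/y}$ and
\begin{align*}
X_+(t)&=\frac{2t}{\pi}+\frac1y\Big(\cot t+4\sum_{n\geq1}\frac{\varrho^{2n}}{1-\varrho^{2n}}\sin2nt\Big),\\
X_-(t)&=\frac{2t}{\pi}+\frac4y\sum_{n\geq1}\frac{\varrho^{n}}{1-\varrho^{2n}}\sin2nt.
\end{align*}

\begin{lem}\label{lame}
Let $q=-12\wp(z+\omega_3)$ and $j\in\cZ$. Put $X=X_+$ if $j>N$ and $X=X_-$ if $j<N$. The equation $X(t)=j/N$ has a unique solution $t_j\in(0,\pi/2)$, which is analytic in $y$, and $\pm i\nu_j$ are eigenvalues of $\cA$ for
\[
\nu_j=\frac{N^3}{2y^2}X''(t_j),
\]
whenever this is nonzero. For fixed $y$, $\nu_j=j^3+\cO(j)$ as $j\to\infty$. As $y\to0$,
\[
m=N^2\Big(\frac1{y^2}-\frac{6}{\pi y}\Big)+\cO(y^{-2}\varrho^2).
\]
\end{lem}

\begin{proof}
We use standard facts about the Weierstrass functions \cite{WW}. In this proof $\sigma,\zeta,\eta_1,\eta_3$ have their usual meaning in that theory. Let
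\[
w(z)=\Big(\frac{\sigma(z+a)}{\sigma(z)}e^{-\zeta(a)z}\Big)^2.
\]
The expression in parentheses solves Lam\'e's equation with potential $2\wp+\wp(a)$. This and the addition theorem give
\[
w'''=(8\wp+4\wp(a))w'+4\wp'w,\qquad(\wp-\wp(a))w'=(\wp'-\wp'(a))w.
\]
Hence $-w'''+12\wp w'=-4\wp'(a)w$. So $v=w'(z+\omega_3)$ satisfies $\cA v=-4\wp'(a)v$, and $v\neq0$ if $\wp'(a)\neq0$.

Put $Z(a)=\zeta(a)-\eta_1a/\omega_1$. Translation by $2\pi$ multiplies $w$ by $e^{-4\pi Z(a)}$. Thus $v$ is $2\pi$-periodic when $Z(a)=-ij/2$, and the eigenvalue is $4Z''(a)$. The Fourier series of $\zeta$ with respect to the period $2\omega_3$, together with Legendre's relation $\eta_1\omega_3-\eta_3\omega_1=i\pi/2$, gives
\[
Z\Big(\frac{2\omega_3t}{\pi}\Big)=-\frac{iN}{2}X_+(t),\qquad Z\Big(\omega_1+\frac{2\omega_3t}{\pi}\Big)=-\frac{iN}{2}X_-(t).
\]
This yields the formula for $\nu_j$.

We have $Z'=-\wp-\eta_1/\omega_1$. The number $-\eta_1/\omega_1$ is the mean of $\wp$ on the line $\omega_3+\RM$, so it lies strictly between $\wp(\omega_3)$ and $\wp(\omega_1+\omega_3)$. For $0<t<\pi/2$, $\wp$ is below the first of these values on the first segment above, and above the second value on the second segment. So $X_\pm'\neq0$ there. It follows that $X_+$ maps $(0,\pi/2)$ onto $(1,\infty)$, and $X_-$ maps it onto $(0,1)$, with analytic inverses. The behavior for large $j$ follows from $X_+(t)=(yt)^{-1}+\cO(t)$. Finally $m=-12\eta_1/\omega_1$, and its expansion follows from Legendre's relation and $\eta_3\omega_3=\frac{\pi^2}{12}+\cO(\varrho^2)$.
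\end{proof}

\begin{lem}\label{independent}
The functions $1$, $m(y)$ and $\nu_j(y)$, $j\in\cZ$, are linearly independent over $\QM$.
\end{lem}

\begin{proof}
Suppose that a finite integer combination $k_0+k_1m+\sum\ell_j\nu_j$ vanishes identically, and let $y\to0$. For $j<N$ the function $\nu_j$ is $\cO(y^{-3}\varrho)$, which is smaller than any power of $y$.

\emph{The modes $j>N$.} Put $s=2/\pi$, $x_j=j/N-1>0$ and $u=\cot t_j$. Up to exponentially small errors,
\[
u=y(x_j+s\arctan u),\qquad y^3\nu_j=N^3(u+u^3).
\]
So $y^3\nu_j$ has an asymptotic series in $y$ whose coefficients are polynomials in $s$ with rational coefficients. The part of $u+u^3$ that is linear in $s$ is
\[
y(1+3y^2x_j^2)\arctan(yx_j)=x_jy^2+\sum_{n\geq1}(-1)^n\Big(\frac1{2n+1}-\frac3{2n-1}\Big)x_j^{2n+1}y^{2n+2}.
\]
The series of $y^3$ and of $y^3m$ contain no terms of degree four or more. Since $s$ is transcendental, it follows that $\sum_{j>N}\ell_jx_j^{2n+1}=0$ for all $n\geq1$. The $x_j$ are distinct and positive, so $\ell_j=0$ for $j>N$. Since $m\to\infty$ and the remaining $\nu_j$ tend to zero, we also have $k_1=k_0=0$.

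\emph{The modes $j<N$.} Put $\epsilon=4\pi\varrho/y$ and
\[
K(E,\varrho)=\sum_{n\geq1}\frac{\varrho^{n-1}}{1-\varrho^{2n}}\sin nE.
\]
Then $E_j^*=2t_j$ satisfies
\[
E_j^*+\epsilon K(E_j^*,\varrho)=\frac{\pi j}{N},\qquad\nu_j=\frac{8N^3\varrho}{y^3}K_{EE}(E_j^*,\varrho).
\]
Regard $\epsilon$ and $\varrho$ as independent variables. Then $\sum\ell_jK_{EE}(E_j^*,\varrho)$ is a convergent power series in them that vanishes on the curve $(\epsilon,\varrho)=(4\pi\varrho/y,\varrho)$. We claim that it vanishes identically. If not, on this curve its lowest homogeneous part equals $\varrho^n$ times a nonzero polynomial in $1/y$, while the remainder is $\cO((\varrho/y)^{n+1})$. This is impossible because $\varrho$ is exponentially small.

Setting $\varrho=0$, we find $\sum\ell_j\sin E_j^*=0$ for all small $\epsilon$, where now $E_j^*$ solves Kepler's equation $E+\epsilon\sin E=\pi j/N$. By Lagrange's formula,
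\[
\sin E_j^*=\sum_{n\geq1}\frac{(-\epsilon)^{n-1}}{n!}\,\frac{d^{n-1}}{dx^{n-1}}\sin^nx\,\Big|_{x=\pi j/N}.
\]
The $n$-th coefficient is an odd trigonometric polynomial in $x$ of degree exactly $n$. By induction, $\sum_{j<N}\ell_j\sin(n\pi j/N)=0$ for every $n\geq1$. The discrete sine transform is invertible, so all $\ell_j$ vanish.
\end{proof}

The proof of Theorem \ref{main} is now complete.

\begin{rem}
Alternative (i) occurs on a set of positive measure for every $N$, and for every $f$ for which $\Lambda$ is nonempty. Indeed, near the point given by Lemma \ref{onepoint} the nonzero eigenvalues stay simple, and hence imaginary. Also, almost every wave in Theorem \ref{main} that is spectrally stable on $L^2(\RM)$, such as the stable small waves of \cite{H,HK,HP}, satisfies (i) for all $N$ at once.
\end{rem}

\section{Concluding Remarks}

We have shown that, outside a set of measure zero, the spectrum governs the nonlinear response of periodic gBBM and gKdV waves to subharmonic perturbations on every polynomial time scale. Either some perturbation escapes in logarithmic time, or none escapes in polynomial time. Each mode of negative energy contributes an adiabatic invariant, and finitely many of these take the place of the higher conservation law used for integrable equations.

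Section 4 uses little about the equations. It requires a flow that is smooth in the energy space up to a translation, a Hessian with finitely many negative directions, and eigenfunctions that are localized in frequency, with multipliers converging to one. We expect it to apply to other one dimensional Hamiltonian equations, where the main task would be an analogue of Lemma \ref{onepoint}.

Several questions remain. Our constants depend on $N$, so the result says nothing about localized perturbations. We have not studied the exceptional waves, for which resonances between modes of opposite energy may cause nonlinear instability. Finally, we do not know whether a Diophantine wave with $N\geq2$ is stable for all time, or whether a form of Arnold diffusion eventually sets in.

\end{document}
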